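\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\dd}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal S}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Eigenvalue rays of non-self-adjoint band operators]{Eigenvalues of non-self-adjoint Jacobi and band operators with polynomial entries concentrate on finitely many rays}
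\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the form of the eigenvalue asymptotics for elliptic block band operators whose entries are polynomials in the index. No symmetry, sectoriality or genericity is assumed. If the operator has order $d$ and a non-empty resolvent set, then its eigenvalues concentrate in finitely many directions, and the counting function in each direction is asymptotic to a multiple of $R^{1/d}$. The directions and densities are confined to a finitely generated group that does not depend on the lower order terms, and they satisfy a sum rule. The result covers complex Jacobi operators with polynomial weights modulated with any period, as well as elliptic differential systems of any order with polynomial coefficients on the line or trigonometric polynomial coefficients on the circle.
\end{abstract}

\maketitle

\section{Introduction}

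We study the large eigenvalues of an operator $J$ in $\ell^2(\N_0;\C^m)$ given by a band matrix $\mathcal J=(J_{j,k})_{j,k\ge0}$. Its $m\times m$ blocks vanish for $|j-k|>b$ and, for all sufficiently large $j$,
\begin{equation}\label{eq:J}
J_{j,j+l}=\left(\frac{j!}{(j+l)!}\right)^{s}P_l(j),\qquad \deg P_l\le d+sl,\qquad |l|\le b.
\end{equation}
Here $P_l$ are complex matrix polynomials, and $d>0$ and $s$ are rational numbers. The basic case is $s=0$; the value $s=1/2$ gives polynomials in the creation and annihilation operators. The \emph{principal symbol} is
\[
a(w)=\sum_{|l|\le b}a_lw^l,\qquad a_l=\lim_{j\to\infty}j^{-d}J_{j,j+l},
\]
and $J$ is called \emph{elliptic} if $\det a(w)\ne0$ for $|w|=1$.

Jacobi matrices with periodically modulated polynomial entries take this form when each period is made into a block. An example is the operator $J(\alpha)$ of Siegl and \v Stampach \cite{SS}, with zero diagonal and off-diagonal $1,2\alpha,3,4\alpha,\dots$, for which $d=1$ and
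\begin{equation}\label{eq:alpha}
a(w)=2\begin{pmatrix}0&1+\alpha/w\\ 1+\alpha w&0\end{pmatrix}.
\end{equation}
It is elliptic exactly when $|\alpha|\neq1$, that is, away from the spectral phase transition found in \cite{SS}. For $|\alpha|<1$, its eigenvalues are the odd multiples of $\pi/(2K(\alpha))$, where $K$ is the complete elliptic integral. They lie on two rays, although for non-real $\alpha$ the Weyl law would spread them over two sectors. The proof in \cite{SS} rests on an exact solution in elliptic functions.

We show that this concentration does not depend on exact solvability. Let $N(R;I)$ count, with algebraic multiplicity, the eigenvalues with $0<|\lambda|\le R$ and $\arg\lambda\in I$. For \emph{every} elliptic $J$ with a non-empty resolvent set, there are finitely many angles $\theta_j$ and numbers $\kappa_j>0$ such that
\begin{equation}\label{eq:main}
N(R;I)=R^{1/d}\sum_{\theta_j\in I}\kappa_j+o(R^{1/d}),\qquad R\to\infty,
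\end{equation}
for every arc $I$ whose endpoints differ from the $\theta_j$. The theorem describes the distribution, not single eigenvalues. We obtain constraints on $\theta_j$ and $\kappa_j$, but no closed formula for each of them.

Periodically modulated Jacobi operators have been studied mostly in the self-adjoint case, see \cite{JN,ST}. For complex entries, \'Swiderski \cite{Sw} treats the continuous spectrum of perturbations of real modulations and Malejki \cite{Ma} the eigenvalues of matrices with a dominant diagonal. For elliptic operators far from self-adjoint ones, Agranovich and Markus \cite{AM} obtained bounds for the counting function rather than its asymptotics. Rays of eigenvalues were found by Davies \cite{Da} for systems with piecewise constant coefficients, where the characteristic function is an exponential polynomial. Scalar second order equations can be treated by the complex WKB method \cite{Fe}. Some strong hypothesis on the coefficients is necessary, since random lower order terms restore the Weyl law almost surely \cite{BM}. For finite band matrices with slowly varying complex entries, concentration on curves was proved in an example by Blaschke and \v Stampach \cite{BS} and for classes of discrete Schr\"odinger operators by Shapiro \cite{Sh}, who also showed that convergence can fail without genericity.

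The closest predecessor of our method is the work of Simpson \cite{Si1,Si2}. He expanded the monodromy of a differential system with a large parameter in iterated integrals, and moved the cycles of integration by a gradient flow. He concluded that, for a generic system on a compact Riemann surface, the exponential growth of the monodromy is described by a polygon. We follow this strategy. Our systems have poles, Jordan blocks and degenerate turning points, so we construct a different flow, which is insensitive to them. The volume estimate for the deformed cycles is modelled on Sauzin's \cite{Sa}.

Section~\ref{sec:gen} introduces $J$ and its finite sections. Section~\ref{sec:ode} contains the deformation argument. In Section~\ref{sec:fin}, the characteristic polynomial of a finite section is expressed through a monodromy matrix, and its normalized logarithm is shown to have a piecewise harmonic limit along a large set of sizes. The main results, Theorems~\ref{thm:main} and~\ref{thm:sum}, are proved in Section~\ref{sec:main}, and Section~\ref{sec:diff} applies them to differential operators. Two appendices collect facts on subharmonic functions and prove a growth theorem used in Section~\ref{sec:fin}.

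\section{General properties of $J$}\label{sec:gen}

Ellipticity is assumed throughout. Let $J$ be the closure of $\mathcal J$ defined on finitely supported sequences, and let $W=\diag((j+1)^d)_{j\ge0}$. The letters $C$ and $c$ denote positive constants that may change from line to line.

\begin{prop}\label{prop:basic}
One has $\Dom J=\Dom W$. If $\sigma(J)\ne\C$, then the resolvent is compact, its singular values are $O(k^{-d})$, and there are $O(R^{1/d})$ eigenvalues with $|\lambda|\le R$.
\end{prop}

\begin{proof}
The bounded operator $B=\mathcal JW^{-1}$ is a compact perturbation of the block Toeplitz operator $(a_{k-j})_{j,k\ge0}$, so it is Fredholm. Since $W^{-1}$ is injective, $\|y\|\le C(\|By\|+\|W^{-1}y\|)$. Hence the graph norms of $J$ and $W$ are equivalent. The rest follows from $(J-\lambda)^{-1}=W^{-1}(B-\lambda W^{-1})^{-1}$ and Weyl's inequality between eigenvalues and singular values.
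\end{proof}

We use two standard facts on bounded band operators $T$. If $T$ is invertible, then
\begin{equation}\label{eq:decay}
\|(T^{-1})_{j,k}\|\le Ce^{-c|j-k|},
\end{equation}
with constants depending only on the bandwidth and on bounds for $\|T^{\pm1}\|$, see \cite{DMS}. If real functions $\chi_i$ have boundedly overlapping supports, $\sum\chi_i^2=1$ and $|\chi_i(j+1)-\chi_i(j)|\le\eps$, then estimating commutators gives
\begin{equation}\label{eq:loc}
\sum_i\|T\chi_iy\|^2\le2\|Ty\|^2+C\eps^2\|y\|^2.
\end{equation}

A ray from the origin is called \emph{free} if it contains no eigenvalue of $a(w)$ for any $|w|=1$.

\begin{prop}\label{prop:free}
All sufficiently large points of some open sector around a free ray belong to the resolvent set. If $z_1,\dots,z_k\ne0$ lie on free rays, $kd>1$ and $f(z)=\prod_i(z-z_i)^{-1}$, then
\[
\lim_{R\to\infty}\frac1R\tr f(R^{-d}J)=\frac1{2\pi}\int_0^{2\pi}\!\!\int_0^\infty\tr f\big(x^da(e^{\ii t})\big)\,\dd x\,\dd t.
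\]
\end{prop}

\begin{proof}
Let $z$ vary in a compact set of non-zero points on free rays, and put $B_R=(R^{-d}J-z)(1+R^{-d}W)^{-1}$. As $R\to\infty$, the entries in row $j$ of $B_R$ differ by $o(1)$, uniformly in $j$, from the coefficients of
\[
\frac{x^da(w)-z}{1+x^d},\qquad x=j/R.
\]
This symbol is continuous and invertible for $x\in[0,\infty]$, $|w|=1$, and it equals $-z$ at $x=0$. Apply \eqref{eq:loc} with supports of length about $\sqrt R$. On each support, $B_R$ is within $o(1)$ of a uniformly invertible Laurent operator, which is the scalar $-z$ near $j=0$. Thus $B_R$, and likewise $B_R^*$, is uniformly bounded below for large $R$. This proves the first claim.

Now $(R^{-d}J-z)^{-1}=(1+R^{-d}W)^{-1}B_R^{-1}$. By \eqref{eq:decay}, the $j$th diagonal block of $f(R^{-d}J)$ is $O((1+(j/R)^d)^{-k})$, and it tends to $\frac1{2\pi}\int f(x^da(e^{\ii t}))\dd t$ when $j/R\to x>0$. Dominated convergence gives the formula.
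\end{proof}

Assume next that $0\notin\sigma(J)$, so that $B$ is invertible. The Laurent operator $(a_{k-j})_{j,k\in\Z}$ is invertible and its compression to $j,k>0$ has index zero. Hence $A_-=(a_{k-j})_{j,k\le0}$ has index zero too. Choose a matrix $(K_{j,k})$, supported in $-j_1<j,k\le0$ and depending only on $a$, such that $A_-+K$ is invertible. Enlarge $b$ to cover $K$, and let \eqref{eq:J} hold for $j>j_0\ge b$.

Put $n'=n+j_0+j_1$. We define $J_n$ as the section $(J_{j,k})_{j,k\le n'}$ with
\begin{equation}\label{eq:corner}
n^{d+s(k-j)}(j!/k!)^sK_{j-n',k-n'}=n^d\big(K_{j-n',k-n'}+o(1)\big)
\end{equation}
added to the entries in its lower corner. Let $W_n$ be the corresponding section of $W$.

\begin{lem}\label{lem:stable}
For large $n$, the matrices $B_n=J_nW_n^{-1}$ and their inverses are uniformly bounded.
\end{lem}

\begin{proof}
Use \eqref{eq:loc} with two functions supported in $[0,2n/3]$ and $[n/3,n']$. On the first support $B_n$ acts as $B$. On the second it is within $o(1)$ of a translate of $A_-+K$.
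\end{proof}

\section{Differential systems with a large parameter}\label{sec:ode}

This section is independent of $J$. We consider a system of size $N$,
\begin{equation}\label{eq:sys}
Y'(x)=\eta\,A(x,\eta^{-\eps_0},z)\,Y(x),\qquad \eta\in\mathbb S:=\{|\eta|>1/4,\ |\arg\eta|<\pi\},
\end{equation}
where $1/\eps_0\in\N$ and the entries of $A(x,h,z)$ are arbitrary polynomials in $x,x^{-1},h,z$.

\subsection{Preliminaries}

Bring $\Phi=A(x,0,z)$ to Jordan form over the algebraic closure of $\C(x,z)$,
\begin{equation}\label{eq:jordan}
\Theta^{-1}\Phi\,\Theta=\diag(\xi_1,\dots,\xi_N)+\mathsf N,
\end{equation}
with $\mathsf N$ constant and supported on the superdiagonal. Choose a square-free polynomial $Q(x,z)$, divisible by $x$, such that the following holds off $Q=0$. All branches of $\Theta^{\pm1}$ and $\xi_i$ are holomorphic, and each difference $\xi_i-\xi_j$ vanishes either identically or nowhere. Fix $x_0$ with $Q(x_0,\cdot)\not\equiv0$. Let $Z$ be the finite set consisting of $0$ and the zeros of $Q(x_0,\cdot)$, of the leading coefficient of $Q$ in $x$, and of its discriminant in $x$.

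For $z\notin Z$ put
\[
E=\{x:Q(x,z)=0\},\qquad X=\C\setminus E,\qquad \rho(x)=\dist(x,E).
\]
The points of $E$ move holomorphically with $z$ and do not collide. The pairs $(x,\xi)$, where $x\in X$ and $\xi$ is an eigenvalue of $\Phi$, form an unramified covering $\Sigma$ of $X$. It carries the form $\omega=\xi\,\dd x$. Points above $x_0$ are called \emph{marked}. Given two local sheets $\xi,\tilde\xi$ and a function $\psi$ on $\Sigma$, we write $\psi,\tilde\psi$ for its restrictions to these sheets, regarded as functions of $x$.

\begin{lem}\label{lem:forms}
Let $\Omega\subset\C\setminus Z$ be a simply connected domain. There is a holomorphic map $\Pi=(\Pi_1,\dots,\Pi_r):\Omega\to\C^r$ such that, for every $z\in\Omega$,
\begin{equation}\label{eq:decomp}
\omega=\sum_{l=1}^r\Pi_l(z)\,\dd\psi_l+\dd\phi,
\end{equation}
where $\psi_l:\Sigma\to\R/\Z$ and $\phi:\Sigma\to\C$ are smooth and vanish at the marked points. Moreover, with constants $C,\delta_0>0$ locally uniform in $z$, any two local sheets satisfy:
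\begin{enumerate}
\item[(i)] $\rho|\nabla\psi_l|\le C$ and
$\ \rho|\xi'-\tilde\xi'|+|\nabla(\psi_l-\tilde\psi_l)|+\rho|\nabla^2(\psi_l-\tilde\psi_l)|\le C|\xi-\tilde\xi|$;
\item[(ii)] wherever $\rho|\xi-\tilde\xi|\le\delta_0$, one has $\psi_l=\tilde\psi_l$ and $|\phi-\tilde\phi|\le C\rho|\xi-\tilde\xi|$.
\end{enumerate}
\end{lem}

\begin{proof}
Use the coordinate $u=x-x_*$ near $x_*\in E$ and $u=1/x$ near $\infty$. On each end of $\Sigma$ we have $\omega=\varrho\,\dd u/u+\dd\phi_0$, where $\phi_0$ is a Puiseux series without constant term. For two distinct sheets near $u=0$,
\begin{equation}\label{eq:unit}
(\xi-\tilde\xi)\,\dd x=u^{\mu}U\,\frac{\dd u}u,\qquad\text{so that}\qquad \rho|\xi-\tilde\xi|\asymp|u|^\mu .
\end{equation}
Here $U$ is a holomorphic function of $z$ and a root of $u$, and $\mu\in\Q$ is chosen so that $U\not\equiv0$ at $u=0$. As $U$ has no zeros for $u\ne0$, it has none for $u=0$ either, by Hurwitz's theorem. Call two ends \emph{linked} if they contain sheets with $\mu>0$. Linked ends have the same $\varrho$.

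Let $\Sigma^\circ$ be $\Sigma$ without the marked points. Consider the smooth closed complex $1$-forms on $\Sigma$ that vanish near the marked points and equal $k\,\dd\arg u/2\pi$ far out in each end, with constants $k$ that agree on linked ends. Let $H$ be the space of these forms modulo $\dd C_c^\infty(\Sigma^\circ)$.

We claim that $H$ has a finite basis of forms $\dd\psi_l$, where $\psi_l:\Sigma\to\R/\Z$ vanishes near the marked points and equals $k\arg u/2\pi$ with $k\in\Z$ far out in each end. The classes with all $k=0$ form $H^1_c(\Sigma^\circ;\C)$, which is finite-dimensional and spanned by differentials of compactly supported circle-valued maps. In general the constants $k$ satisfy linear equations with integer coefficients, namely the linking conditions and Stokes' formula on each component of $\Sigma$. Every integer solution is realized by some $\psi$, because a circle-valued map on the boundary of a connected compact oriented surface extends whenever its total degree is zero. This proves the claim.

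Let $\phi_1$ be a smooth function equal to $\phi_0+\varrho\log|u|$ in the ends and, near each marked point, to the primitive of $\omega$ that vanishes there. Then $\omega-\dd\phi_1$ defines a class in $H$. Denoting its coordinates by $\Pi_l$, we obtain \eqref{eq:decomp} with $\phi-\phi_1\in C_c^\infty(\Sigma^\circ)$.

For $z$ near $z_0$, identify the surfaces by lifting the diffeomorphism
\[
x\mapsto x+\sum_{x_*}\chi_{x_*}(x)\big(x_*(z)-x_*(z_0)\big),
\]
where $\chi_{x_*}$ is a cut-off around $x_*(z_0)$. It preserves $u$ in the ends and is the identity near $x_0$. We use it to transport the $\psi_l$ and the cut-offs that define $\phi_1$. The pull-back of $\omega-\dd\phi_1$ is holomorphic in $z$, hence so is $\Pi$. Isotopic identifications act in the same way on $H$. Therefore a basis chosen at one point is carried unambiguously over all of $\Omega$.

Over a compact part of $X$, distinct sheets are uniformly separated, so (i) is clear and (ii) is void for small $\delta_0$. In the ends, $\rho|\xi'-\tilde\xi'|\le C|\xi-\tilde\xi|$ by \eqref{eq:unit}, and $\nabla^i\psi_l=O(\rho^{-i})$. If $\mu\le0$, then $\rho|\xi-\tilde\xi|$ is bounded below and we conclude as before. If $\mu>0$, then $\psi_l=\tilde\psi_l$ and $\phi-\tilde\phi=O(|u|^\mu)$.
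\end{proof}

The objects $x_0$, $Z$ and $\Pi$ depend only on $\Phi$. For $\nu\in\Z^r$ we write $\nu\cdot\Pi=\sum\nu_l\Pi_l$ and $|\nu|=\max|\nu_l|$.

\subsection{Labelled paths}

Regard $\xi_1,\dots,\xi_N$ as functions on the universal cover $\tilde X$. Paths starting at $x_0$ are lifted from a fixed base point. A \emph{labelling} is a step function $\sigma:[0,1]\to\{1,\dots,N\}$ with any number of jumps. The distance between two labellings is the measure of the set where they differ.

Let $p\ge2$ and $I_k=[(k-1)/p,k/p)$. Let $v=(v_1,\dots,v_N):[0,1]\to\C^N$ be constant on each $I_k$. A pair $(\sigma,v)$ determines a path and a speed,
\[
x(t)=x_0+\int_0^tv_{\sigma(t')}(t')\,\dd t',\qquad \|v\|_\sigma=\sup_{i,t}\frac{|v_i(t)|}{\rho(x(t))}.
\]
It is called \emph{$p$-admissible} if the path is closed, lies in $X$, and $\|v\|_\sigma<\beta p$. The constant $\beta\in(0,1/4]$ is fixed in the next lemma. We denote by $g$ and $g_l$ the integrals of $\omega$ and $\dd\psi_l$ along the discontinuous path $t\mapsto(x(t),\xi_{\sigma(t)}(x(t)))$ in $\Sigma$.

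For $1\le k<p$ put
\[
V_k=I_k\cup I_{k+1},\quad x^k=x(k/p),\quad \rho_k=\rho(x^k),\quad \mu_{k,i}=p\,|\{t\in V_k:\sigma(t)=i\}|.
\]
Let $e_{ij}=|\xi_i-\xi_j|/(\xi_i-\xi_j)$, with $e_{ij}=0$ if $\xi_i\equiv\xi_j$. Define
\[
\Xi_k=\rho_k\sum_{i<j}\mu_{k,i}\mu_{k,j}|\xi_i-\xi_j|(x^k),\qquad
w^k_i=p\rho_k\,\mathbf 1_{V_k}\sum_j\mu_{k,j}e_{ij}(x^k),
\]
and $\Xi=\sum_k\Xi_k$, $w=\sum_kw^k$. The number $\Xi$ measures how much the path mixes different sheets. The lemma says that either $g$ can be moved by varying $v$ in the direction $w$, or $g$ is close to some $\nu\cdot\Pi$.

\begin{lem}\label{lem:var}
There are $\beta,\delta_1,C>0$, independent of $p$ and locally uniform in $z$, such that every $p$-admissible pair satisfies:
\begin{enumerate}
\item[(i)] $\int_0^1w_\sigma=0$, $\ |w_i(t)|\le Cp\rho(x(t))$ and $|\int_0^tw_\sigma|\le C\rho(x(t))$;
\item[(ii)] the directional derivatives with respect to $v$ obey $|\partial_wg|\ge\Xi/2$ and $|\partial_{\zeta w}g_l|\le C|\zeta|\,\Xi$ for $\zeta\in\C$;
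\item[(iii)] if $\Xi\le\delta_1$, there is $\nu\in\Z^r$ with $|g-\nu\cdot\Pi|\le C\Xi$ and $|g_l-\nu_l|\le1$ for all $l$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $\rho$ is $1$-Lipschitz, on $V_k$ we have $|x(t)-x^k|\le2\beta\rho_k$ and $|v_i|\le2\beta p\rho_k$. By the antisymmetry of $e_{ij}$, the displacement $y^k(t)=\int_0^tw^k_\sigma$ vanishes outside $V_k$. As $\sum_i\mu_{k,i}=2$, we have $|w^k_i|\le2p\rho_k$ and $|y^k|\le4\rho_k$. This gives (i).

Let $j_k$ be a label that occupies at least the fraction $1/N$ of $I_k$. For $j\in\{j_k,j_{k+1}\}$ we have $\mu_{k,j}\ge1/N$, so the functions $f_i=\xi_i-\xi_j$ satisfy
\begin{equation}\label{eq:major}
\rho_k\sum_i\mu_{k,i}|f_i(x^k)|\le N\Xi_k.
\end{equation}
The variation $w^k$ fixes the ends of $x|_{V_k}$, so it does not change the integral of the closed form $\xi_j\dd x$. Hence
\[
\partial_{w^k}g=\int_{V_k}\big(f_\sigma(x)\,w^k_\sigma+f'_\sigma(x)\,y^kv_\sigma\big)\dd t .
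\]
If $x$ is replaced by $x^k$ in the first term, that term becomes
\[
\rho_k\sum_{i,i'}\mu_{k,i}\mu_{k,i'}(\xi_i-\xi_j)\,e_{ii'}\big|_{x^k}=\Xi_k,
\]
again by antisymmetry. Lemma~\ref{lem:forms}(i) gives $|f_i(x)-f_i(x^k)|\le C\beta|f_i(x^k)|$ and $\rho_k|f_i'(x)|\le C|f_i(x^k)|$ on $V_k$. By \eqref{eq:major}, $|\partial_{w^k}g-\Xi_k|\le C\beta\Xi_k$, and we fix $\beta$ so that $C\beta\le1/2$. The same computation for the closed form $\dd\psi_l$, with the bounds on $\nabla(\psi_l-\tilde\psi_l)$ and $\nabla^2(\psi_l-\tilde\psi_l)$, gives $|\partial_{\zeta w^k}g_l|\le C|\zeta|\Xi_k$. Summing over $k$ proves (ii).

For (iii), keep the path $x(\cdot)$ but lift it to $\Sigma$ with the label $j_k$ on all of $I_k$. By \eqref{eq:major} and Lemma~\ref{lem:forms}(i), the integrals $g^*,g_l^*$ along the new lift differ from $g,g_l$ by at most $C\Xi$. The new lift jumps only at the times $k/p$, where $\rho_k|\xi_{j_k}-\xi_{j_{k+1}}|\le N^2\Xi_k$. If $N^2\Xi\le\delta_0$, Lemma~\ref{lem:forms}(ii) shows that $\psi_l$ is continuous along it and that the jumps of $\phi$ add up to at most $C\Xi$. The lift begins and ends at marked points. Thus $\nu_l:=g_l^*$ is an integer, and $|g^*-\nu\cdot\Pi|\le C\Xi$ by \eqref{eq:decomp}.
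\end{proof}

For a finite set $\cS\subset\C$, $M\ge0$, $|\theta|\le\pi/8$ and $\eps>0$, let
\[
\mathcal K(\cS,M,\theta,\eps)=\{\zeta:\Re\zeta\le-M\}\cup\big\{\zeta:\dist\big(\zeta,\cS-e^{\ii\theta}[0,\infty)\big)\le\eps\big\}.
\]
It is essential that the set $\cS$ in the next statement does not depend on $\eps$ or $\theta$.

\begin{prop}\label{prop:flow}
Let $\gamma$ be a polygonal loop in $X$ based at $x_0$, with its sides traversed linearly in equal times. There is $C_0$, locally uniform in $z$, such that the following holds for all $M,\theta,\eps$ with
\begin{equation}\label{eq:SM}
\cS_M=\{\nu\cdot\Pi(z):\nu\in\Z^r,\ |\nu|\le C_0(1+M)\}.
\end{equation}
There is a bounded Lipschitz map $(\sigma,\tau)\mapsto v(\sigma,\tau)\in L^\infty([0,1];\C^N)$, defined for all labellings and $0\le\tau\le\tau_*$, with $v_i(\sigma,0)=\gamma'$. The corresponding paths are closed, their lifts stay in one compact subset of $\tilde X$, and
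\[
g(\sigma,v(\sigma,\tau_*))\in\mathcal K(\cS_M,M,\theta,\eps)\quad\text{for every }\sigma.
\]
\end{prop}

\begin{proof}
For $v_i=\gamma'$, the numbers $|g|$ and $|g_l|$ have a bound $R_0$ that is independent of $\sigma$ and locally uniform in $z$. Put $\tau_*=2(M+R_0)$. With $C$ from Lemma~\ref{lem:var}, choose $C_0$ so that $R_0+2C\tau_*+1\le C_0(1+M)$ for all $M$.

Take Lipschitz functions $\chi,\chi_1$ with values in $[0,1]$ as follows. The function $\chi$ vanishes within distance $\eps/2$ of $\cS_M$ and equals $1$ at distance at least $\eps$. With $\delta=\min(\delta_1,\eps/(2C))$, the function $\chi_1$ vanishes on $[0,\delta/2]$ and equals $1$ on $[\delta,\infty)$. For each $\sigma$, solve the finite-dimensional equation
\begin{equation}\label{eq:flow}
\frac{\dd v}{\dd\tau}=-e^{\ii\theta}\chi(g)\,\chi_1(\Xi)\,\frac{w}{\partial_wg}.
\end{equation}

\emph{Existence.} The lift of a $p$-admissible path has length less than $\beta p$ in the complete metric $|\dd x|/\rho$, so it lies in a fixed compact subset of $\tilde X$. On $p$-admissible pairs, therefore, $v$ is bounded and the lifted path is a Lipschitz function of $(\sigma,v)$. The same is then true of $\mu_{k,i}$, $\Xi$, $w$, $g$ and $\partial_wg$. By Lemma~\ref{lem:var}(ii), the right side of \eqref{eq:flow} is bounded and Lipschitz. By Lemma~\ref{lem:var}(i), paths remain closed and $\|v\|_\sigma$ grows at a rate at most $C_\eps p$, with $C_\eps$ independent of $p$ and $\sigma$.

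Start with $p$ so large that $\|v\|_\sigma\le\beta p/2$. The solution stays $p$-admissible for the time $\beta/(4C_\eps)$. After this time, replace $p$ by $2p$, which restores $\|v\|_\sigma\le\beta p/2$, and continue. Finitely many stages reach $\tau_*$. Gronwall's inequality gives the Lipschitz dependence on $\sigma$.

\emph{Final position.} By Lemma~\ref{lem:var}(ii), $|g_l|\le R_0+2C\tau_*$ throughout. If $\Xi<\delta$ at some moment, Lemma~\ref{lem:var}(iii) then gives $\dist(g,\cS_M)\le\eps/2$, so $\chi(g)=0$. Thus the factor $\chi_1$ has no effect. Since $g$ is holomorphic in $v$, we get $\dd g/\dd\tau=-e^{\ii\theta}\chi(g)$. If $g$ ever comes within $\eps$ of $\cS_M$, it remains within $\eps$ of $\cS_M-e^{\ii\theta}[0,\infty)$. Otherwise, at the end, $\Re g\le R_0-\tau_*\cos\theta\le-M$.
\end{proof}

\subsection{The monodromy}

We say that a function $F$ on $\mathbb S$ is \emph{of class} $(\cS,M)$ if, for every $|\theta|\le\pi/8$ and $\eps>0$, it has a representation
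\begin{equation}\label{eq:class}
F(\eta)=\int c(\eta,y)\,e^{\eta g(y)}\,\dd\mathfrak m(y).
\end{equation}
Here $\mathfrak m$ is a finite measure, $g$ is bounded with values in $\mathcal K(\cS,M,\theta,\eps)$, $c$ is holomorphic in $\eta\in\mathbb S$, and $|c(\eta,y)|\le C_\delta e^{\delta|\eta|}$ for every $\delta>0$. The class is preserved by linear combinations and by multiplication by powers of $\eta$.

\begin{prop}\label{prop:mono}
Let $\gamma$ be a loop in $\C\setminus\{0\}$ based at $x_0$ and let $z\in\Omega$. For every $M\geq0$, the entries of the monodromy matrix of \eqref{eq:sys} along $\gamma$ are of class $(\cS_M,M)$, with $C_0$ in \eqref{eq:SM} locally uniform in $z$.
\end{prop}

\begin{proof}
Locally in $z$, we may replace $\gamma$ by a homotopic polygonal loop in $X$. Substitute $Y=\Theta\diag(\eta^{-i\eps_0/N})_{i=1}^N\tilde Y$. By \eqref{eq:jordan},
\[
\tilde Y'=\big(\eta\diag(\xi_i)+\Gamma(x,\eta)\big)\tilde Y,\qquad \Gamma=O(|\eta|^{1-\eps_0/N}),
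\]
where $\Gamma$ is holomorphic on $\tilde X\times\mathbb S$ and the bound is locally uniform in $x$. Iterated variation of constants expresses each entry of the transport matrix of this system as a sum, over $k\ge0$ and labels $i_0,\dots,i_k$, of the integrals
\begin{equation}\label{eq:dyson}
\int\exp\Big(\eta\sum_{l=0}^k\int_{x_l}^{x_{l+1}}\xi_{i_l}\dd x\Big)\prod_{l=1}^k\Gamma_{i_li_{l-1}}(x_l,\eta)\ \dd x_1\wedge\dots\wedge\dd x_k .
\end{equation}
Here $x_0$ and $x_{k+1}$ are the ends of the lift of $\gamma$. The chain of integration is $x_l=\gamma(t_l)$, where $0=t_0\le t_1\le\dots\le t_k\le t_{k+1}=1$.

Associate with $(t_1,\dots,t_k)$ the labelling $\sigma$ equal to $i_l$ on $[t_l,t_{l+1})$. Deform the chain by putting $x_l=x(t_l)$, where $x(\cdot)$ is the path of $(\sigma,v(\sigma,\tau))$ from Proposition~\ref{prop:flow}. This is a Lipschitz homotopy in $\tilde X^k$. It keeps each face $t_l=t_{l+1}$ in the complex hypersurface $x_l=x_{l+1}$, on which holomorphic $k$-forms vanish. By Stokes' theorem, \eqref{eq:dyson} does not change. At $\tau=\tau_*$ the exponent is $\eta g$ with $g\in\mathcal K(\cS_M,M,\theta,\eps)$.

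It remains to bound the Jacobian. We have $x_l-x_{l-1}=\int_{t_{l-1}}^{t_l}v_{i_{l-1}}\dd t$, and $v$ is bounded and Lipschitz in each $t_j$ with constants independent of $k$ and of the labels. Hence
\[
\sum_{j=1}^k\Big|\frac{\partial(x_l-x_{l-1})}{\partial t_j}\Big|\le C\big(2+k(t_l-t_{l-1})\big).
\]
The Jacobian is at most the product of these sums, which is at most $(3C)^k$ by the inequality between the arithmetic and geometric means. Give each simplex the measure $k!\,(2N)^{-k}\dd t$. The total mass is finite, and \eqref{eq:class} holds with $|c|\le\sup_k(C|\eta|^{1-\eps_0/N})^k/k!\le\exp(C|\eta|^{1-\eps_0/N})$. Returning to $Y$ only introduces constants and powers of $\eta$.
\end{proof}

\section{Finite sections}\label{sec:fin}

A sequence \emph{converges in density} if it converges after a set of indices of density zero is removed. For a bounded sequence, this is equivalent to its distance from the limit tending to zero in the Ces\`aro mean. The following statement is proved in Appendix~\ref{app:growth}.

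\begin{prop}\label{prop:growth}
Let $F$ be of class $(\cS,M)$, and suppose that $(\cS-\cS)\cap2\pi\ii\Q\subset2\pi\ii\Z$. Then $\max(n^{-1}\log|F(n)|,-M)$ converges in density to an element of $\Re\cS\cup\{-M\}$.
\end{prop}

We return to $J$, assume $0\notin\sigma(J)$, and put $D_n(z)=\det(z-n^{-d}J_n)$.

\begin{lem}\label{lem:det}
There is a system \eqref{eq:sys}, with $\Phi$ depending only on $a,b,d,s$, such that $D_n(z)=c_nF(n,z)$. Here $n^{-1}\log|c_n|$ has a finite limit $c_*$, and $F(\eta,z)$ is a linear combination of entries of monodromy matrices whose coefficients are polynomials in $z$ and $\eta^{\pm\eps_0}$.
\end{lem}

\begin{proof}
Expand the determinant of a scalar matrix of bandwidth $b'$ by choosing a column for each row, from top to bottom. Regard the columns with non-positive indices as used from the start. In a non-zero term, the columns used after $i$ rows are those up to $i-b'$, together with a $b'$-element subset of $\{i-b'+1,\dots,i+b'\}$. This subset and the next column determine the sign contributed by the next row. Hence the determinant is a diagonal entry of a product of matrices of size $\binom{2b'}{b'}$, one for each row. The entries of each factor are zero or, up to fixed signs, entries of that row.

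Apply this to $z-n^{-d}J_n$, conjugated by $\diag((j!/n^j)^s)$. The blocks \eqref{eq:J} of $n^{-d}J_n$ become $n^{-d-sl}P_l(j)$, and the corner \eqref{eq:corner} becomes $K$. Let $1/\eps_0$ be a common denominator of $d$ and $s$, and put $h=n^{-\eps_0}$. Then $n^{-d-sl}P_l(j_0+nx)$ is a polynomial in $x$ and $h$, equal to $a_lx^{d+sl}$ at $h=0$. Grouping the rows into blocks, we get
\[
D_n(z)=y_*^{T}\,T(\tfrac nn,h,z)\cdots T(\tfrac2n,h,z)\,T(\tfrac1n,h,z)\,y_0 .
\]
Here $T$ is a matrix polynomial. The vectors $y_0$ and $y_*$ account for the first $j_0+1$ and the last $j_1$ block rows, and they are polynomial in $z$ and $h^{\pm1}$. Both $T(x,0,z)$ and an integer $L>\deg_xT$ can be determined from $a,b,d,s$.

For $\eta\in\mathbb S$ and $h=\eta^{-\eps_0}$, define $y_k=T(k/\eta,h,z)y_{k-1}$ and
\[
f(x)=\sum_{k\ge0}y_k\frac{(\eta x)^{Lk}}{(Lk)!}.
\]
This function is entire, since $\|y_k\|\le C^{k+1}(k!)^{L-1}$, and it satisfies
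\[
(\eta^{-1}\partial_x)^Lf=T\big(\eta^{-1}(L^{-1}x\partial_x+1),h,z\big)f .
\]
The right side has order less than $L$. Thus $Y=((\eta^{-1}\partial_x)^if)_{0\le i<L}$ solves a system $Y'=\eta A_0(x,h,z)Y$ with polynomial $A_0$, and $Y(0)=(y_0,0,\dots,0)$. Let $U(x,x')$ be its transport matrix from $x'$ to $x$, which is entire.

We take for \eqref{eq:sys} the system
\[
Y_0'=0,\qquad Y_1'=\eta A_0Y_1+\frac{Y_0}x,\qquad Y_2'=\frac{L\eta}xY_2+\frac{Y_1}x .
\]
Let $V(\gamma)$ be the block of its monodromy along $\gamma$ that maps $Y_0$ to $Y_2$. For $\eta=n$, it is $x_0^{Ln}$ times the integral of $U(x,x')x^{-Ln-1}x'^{-1}\dd x'\dd x$ over the pairs for which $x'$ precedes $x$ on $\gamma$. Let $\gamma$ be the circle $|x|=|x_0|$. The integrand is single-valued, so in $V(\gamma^2)-2V(\gamma)$ the integral is over the torus $\gamma\times\gamma$. By Cauchy's formula, this difference is $(2\pi\ii)^2x_0^{Ln}$ times the coefficient of $x^{Ln}$ in $U(x,0)$. The lemma follows with $c_n=(Ln)!\,(nx_0)^{-Ln}$.
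\end{proof}

Cover $\C\setminus Z$ by finitely many simply connected domains $\Omega$, each with its map $\Pi$ from Lemma~\ref{lem:forms}.

\begin{prop}\label{prop:limit}
There are $q\in\N$ and a set $\mathcal N$ of relative density one in $q\N$ along which $u_n=n^{-1}\log|D_n|$ converges in $L^1_{\rm loc}(\C)$ to a subharmonic function $u$. Every point of each $\Omega$ has a neighborhood in which $u$ is continuous and, at each point, equals one of finitely many functions $c_*+\Re(\nu\cdot\Pi)$, $\nu\in\Z^r$.
\end{prop}

\begin{proof}
Those functions $\nu\cdot\Pi$ that are constant with a value in $2\pi\ii\Q$ form a finitely generated group. Choose $q$ so that, for every $\Omega$, this group lies in $2\pi\ii q^{-1}\Z$. Discard the countably many $z$ at which a non-constant $\nu\cdot\Pi$ has a value in $2\pi\ii\Q$.

For the remaining $z$, Proposition~\ref{prop:mono} shows that $F(q\eta,z)$ is of class $(q\cS_M,qM)$, and Proposition~\ref{prop:growth} applies for every $M$. Hence $e^{u_n(z)}$ converges in density along $q\N$ to some $e^{u_*(z)}$, with $u_*(z)\in[-\infty,\infty)$. If $u_*(z)$ is finite, the choice $M=|u_*(z)-c_*|+1$ gives
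\begin{equation}\label{eq:value}
u_*(z)=c_*+\Re(\nu\cdot\Pi(z))\quad\text{for some }\nu\text{ with }|\nu|\le C(1+|u_*(z)|),
\end{equation}
where $C$ is locally uniform in $z$.

The polynomials $D_n$ are monic of degree $mn+O(1)$, and their zeros lie in a fixed disc. Thus $(u_n)$ is locally bounded above and precompact in $L^1_{\rm loc}$, by (S1) of Appendix~\ref{app:sub}. By dominated convergence, $\int|e^{u_n}-e^{u_*}|e^{-|z|}\dd^2z$ tends to zero in the Ces\`aro mean over $q\N$. It therefore tends to zero along a set $\mathcal N$ of relative density one. By precompactness, $u_n\to u$ in $L^1_{\rm loc}$ along $\mathcal N$, where $u$ is subharmonic and $u=u_*$ almost everywhere.

We have $u\in W^{1,1}_{\rm loc}$ by (S2). The gradients of two Sobolev functions agree almost everywhere on the set where the functions agree. So \eqref{eq:value} yields $|\nabla u|\le C(1+|u|)$ almost everywhere, locally in $\Omega$. Then $\operatorname{arsinh}u$ has a locally bounded gradient, and $u$ is locally Lipschitz in $\Omega$. In particular, locally only finitely many $\nu$ occur in \eqref{eq:value}. By continuity, $u$ equals one of the corresponding functions at every point.
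\end{proof}

\section{The distribution of eigenvalues}\label{sec:main}

\subsection{Concentration on rays}

Let $\lambda_k$ be the eigenvalues of $J$, repeated according to algebraic multiplicity, and let
\[
\mu_R=\frac1R\sum_k\delta_{\lambda_k/R^d}.
\]

\begin{thm}\label{thm:main}
Let $J$ be an elliptic operator of the form \eqref{eq:J} with $\sigma(J)\ne\C$. Then there is a finite, possibly empty, family of distinct angles $\theta_j\in\R/2\pi\Z$ and numbers $\kappa_j>0$ with the following properties.
\begin{enumerate}
\item[(i)] For every continuous compactly supported $f$ on $\C$,
\[
\lim_{R\to\infty}\int f\,\dd\mu_R=\sum_j\kappa_j\int_0^\infty f(x^de^{\ii\theta_j})\,\dd x .
\]
In particular, \eqref{eq:main} holds.
\item[(ii)] The numbers $\kappa_je^{-\ii\theta_j/d}$ belong to a finitely generated subgroup of $\C$ that depends only on the principal symbol and on $b,d,s$.
\end{enumerate}
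\end{thm}

\begin{proof}
Adding a constant to $J$ affects neither the hypotheses nor the conclusions, so we assume $0\notin\sigma(J)$.

\emph{Step 1: comparison of $J$ with $J_n$.} Let $\mathsf P$ be the projection onto the indices $j\le n/2$, and put
\[
B(z)=B-n^dzW^{-1}(1-\mathsf P),\qquad B_n(z)=B_n-n^dzW_n^{-1}(1-\mathsf P).
\]
The added terms have norm at most $2^d|z|$. By Lemma~\ref{lem:stable}, both operators are uniformly invertible for large $n$ and for $z$ in a fixed disc around $0$. They agree away from the corner. Applying $B(z)$ to $B_n(z)^{-1}\mathsf Py$, cut off at $j=3n/4$, and using \eqref{eq:decay}, we find a constant $c_0>0$ such that
\begin{equation}\label{eq:close}
\|\mathsf PB(z)^{-1}\mathsf P-\mathsf PB_n(z)^{-1}\mathsf P\|\le Ce^{-c_0n}.
\end{equation}
We have the factorization
\[
J-n^dz=\big(1-n^dzW^{-1}\mathsf PB(z)^{-1}\big)B(z)W .
\]
Holomorphic invertible factors preserve multiplicities, and for a finite rank perturbation of the identity the multiplicity is the order of the zero of the determinant \cite{GS}. So, in this disc, the points $\lambda_k/n^d$ are exactly the zeros of
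\[
f_n(z)=\det\big(1-n^dzW^{-1}\mathsf PB(z)^{-1}\mathsf P\big).
\]
Define $\tilde f_n$ in the same way from $B_n(z)$. Then $D_n(z)$ is a constant multiple of $\tilde f_n(z)\det B_n(z)$.

For $|z|\le\delta$ and any matrix $G$ on the range of $\mathsf P$ with $\|G\|\le C$, Weyl's inequality gives
\[
|\det(1-n^dzW^{-1}G)|\le e^{\eps(\delta)n},\qquad \eps(\delta)=m\int_0^1\log(1+C\delta x^{-d})\,\dd x .
\]
Fix $\delta$ so small that $\eps(\delta)<c_0/2$. Cauchy's estimate in $G$ and \eqref{eq:close} yield, for $|z|\le\delta$ and large $n$,
\begin{equation}\label{eq:ff}
|f_n|,|\tilde f_n|\le e^{\eps(\delta)n},\qquad |f_n-\tilde f_n|\le e^{-c_0n/2},\qquad f_n(0)=\tilde f_n(0)=1 .
\end{equation}

\emph{Step 2: convergence in an annulus.} Take $\mathcal N$ and $u$ from Proposition~\ref{prop:limit}. By \eqref{eq:ff} and (S1), the functions $n^{-1}\log|f_n|$ and $n^{-1}\log|\tilde f_n|$ are precompact in $L^1_{\rm loc}(|z|<\delta)$. Let $v,\tilde v$ be their limits along any subsequence of $\mathcal N$ for which both converge. Then
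\[
\tilde v(0)\ge0,\qquad \max(v,-c_0/2)=\max(\tilde v,-c_0/2).
\]
The harmonic functions $n^{-1}\log|\det B_n(z)|$ have gradients of modulus $n^{-1}|\tr B_n(z)^{-1}B_n'(z)|\le C$. Hence $\tilde v-u$ is harmonic, with a Lipschitz constant independent of the subsequence. It follows that $u(0)$ is finite and
\[
\tilde v(z)\ge u(z)-u(0)-C|z| .
\]
By (S3), the right side exceeds $-c_0/2$ on some small circle centered at $0$ and disjoint from $Z$. Since $u$ is continuous off $Z$, this remains true in an open annulus $\mathcal A\subset\C\setminus Z$, which does not depend on the subsequence. In $\mathcal A$ we get $v=\tilde v$ and $\Delta v=\Delta u$. Therefore $\mu_n\to\Delta u/2\pi$ vaguely in $\mathcal A$ along all of $\mathcal N$.

\emph{Step 3: scaling.} For real $R\to\infty$ there are $n\in\mathcal N$ with $n/R\to1$. The measures $\mu_R$ are locally uniformly bounded by Proposition~\ref{prop:basic}. So $\mu_R$ converges in $\mathcal A$ as $R\to\infty$ without any exceptional set. The identity
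\[
\int f\,\dd\mu_{tR}=t^{-1}\int f(t^{-d}z)\,\dd\mu_R(z),\qquad t>0,
\]
extends the convergence to all dilates of $\mathcal A$, hence to $\C\setminus\{0\}$. It also shows that the limit satisfies $\mu_\infty(t^dV)=t\mu_\infty(V)$ for Borel sets $V$. No mass accumulates at $0$, again by Proposition~\ref{prop:basic}.

The support of $\mu_\infty$ is thus a union of rays. By Proposition~\ref{prop:limit}, near any point of $\mathcal A$ it lies in the zero set of a non-zero real-analytic function, namely the product of the non-zero differences of the finitely many harmonic functions that occur there. If infinitely many rays accumulated at a point of $\mathcal A$, this function would vanish on all nearby circular arcs centered at $0$, hence identically. So there are finitely many rays, and homogeneity gives (i).

\emph{Step 4: proof of \textup{(ii)}.} Take a small disc in $\mathcal A\cap\Omega$ centered on the ray $\arg z=\theta_j$. On each half of it, $u$ is harmonic and so equals a single function $c_*+\Re(\nu\cdot\Pi)$. The difference of these two functions is $\Re S$, with $S\in\Lambda:=\Z^r\cdot\Pi$. On the ray, $\Re S=0$ by continuity, and the jump of the normal derivative of $u$ gives $|S'|=2\pi\kappa_jd^{-1}|z|^{1/d-1}$. Hence
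\[
S(z)=\pm2\pi\ii\,\kappa_j\,(e^{-\ii\theta_j}z)^{1/d}+\text{const}.
\]
The numbers $\zeta$ for which $2\pi\ii\zeta z^{1/d}$ belongs to $\Lambda$ modulo constants form a finitely generated group. There are finitely many domains $\Omega$ and finitely many branches of $z^{1/d}$, and $\Lambda$ depends only on $a,b,d,s$. This proves (ii).
\end{proof}

\begin{rem}
The Weyl law would assert that $R^{-1/d}N(R;I)$ tends to the mean over $|w|=1$ of $\sum|\zeta|^{-1/d}$, where $\zeta$ runs through the eigenvalues of $a(w)$ with $\arg\zeta\in I$. By Theorem~\ref{thm:main}, it fails for every $J$ whose principal symbol has eigenvalues that are not confined to finitely many rays. Part (ii) says that lower order terms can change the rays and densities only within a fixed countable set.
\end{rem}

\subsection{A sum rule}

A complex form of the Weyl law survives. It follows by combining Theorem~\ref{thm:main} with resolvent traces, which were used in \cite{AM} to bound the counting function from below.

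\begin{thm}\label{thm:sum}
Let $J$ be elliptic, and let the rays with arguments $\varphi_1<\varphi_2\le\varphi_1+2\pi$ be free. Then $\sigma(J)\neq\C$ and
\begin{equation}\label{eq:sum}
\sum_{\varphi_1<\theta_j<\varphi_2}\kappa_je^{-\ii\theta_j/d}=\frac1{2\pi}\int_0^{2\pi}\sum_{\substack{\zeta\in\sigma(a(e^{\ii t}))\\ \varphi_1<\arg\zeta<\varphi_2}}\zeta^{-1/d}\,\dd t ,
\end{equation}
where eigenvalues are counted with multiplicity. In particular, if $\varphi_2-\varphi_1\le\pi d$ and the sector contains an eigenvalue of some $a(e^{\ii t})$, then it contains at least one of the rays.
\end{thm}

\begin{proof}
By Proposition~\ref{prop:free}, $\sigma(J)\ne\C$ and there are no large eigenvalues near the two rays. Let $f$ be as in that proposition. By Proposition~\ref{prop:basic}, $f(R^{-d}J)$ is of trace class, and Lidskii's theorem gives $R^{-1}\tr f(R^{-d}J)=\int f\dd\mu_R$. The counting bound of Proposition~\ref{prop:basic} controls the tails of this integral, so Theorem~\ref{thm:main} yields
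\begin{equation}\label{eq:traces}
\sum_j\kappa_j\int_0^\infty f(x^de^{\ii\theta_j})\dd x=\frac1{2\pi}\int_0^{2\pi}\sum_{\zeta\in\sigma(a(e^{\ii t}))}\int_0^\infty f(x^d\zeta)\,\dd x\,\dd t .
\end{equation}
Take arguments in $(\varphi_1,\varphi_1+2\pi)$. Then $\int_0^\infty f(x^d\zeta)\dd x=\zeta^{-1/d}I_f(\zeta)$, where $I_f(\zeta)$ is the integral of $d^{-1}f(y)y^{1/d-1}\dd y$ along the ray through $\zeta$.

For $f=(y-e^{\ii\varphi_1})^{-k}$, $I_f$ is a non-zero beta integral that does not depend on $\zeta$. This proves \eqref{eq:sum} for the full angle. If $\varphi_2<\varphi_1+2\pi$, take also $f=(y-e^{\ii\varphi_1})^{-k}(y-e^{\ii\varphi_2})^{-1}$. Now $I_f$ is constant in each of the two sectors, and the two constants differ by a non-zero residue term. The two instances of \eqref{eq:traces} together give \eqref{eq:sum}. For the last claim, note that all the numbers $\zeta^{-1/d}$ in \eqref{eq:sum} then lie in one open half-plane bounded by a line through $0$.
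\end{proof}

\subsection{Periodically modulated Jacobi operators}

\begin{cor}
Let the off-diagonal and diagonal entries of a complex Jacobi matrix be, on each residue class modulo $m$, polynomials in $n$ of the form $\alpha_nn^d+O(n^{d-1})$ and $\beta_nn^d+O(n^{d-1})$, with $d\in\N$. Suppose that the $m$-periodic Jacobi operator with entries $\alpha_n,\beta_n$ is invertible in $\ell^2(\Z)$. Then either the spectrum is $\C$, or it is discrete and \eqref{eq:main} holds.
\end{cor}

\begin{proof}
Group the indices into blocks of length $m$. We obtain \eqref{eq:J} with $s=0$, and $m^{-d}a(w)$ is the Floquet symbol of the periodic operator.
\end{proof}

For $J(\alpha)$ with $|\alpha|<1$, the eigenvalues of \eqref{eq:alpha} are $\pm2(1+\alpha w)^{1/2}(1+\alpha/w)^{1/2}$, so both imaginary half-axes are free. For the right half-plane, the right side of \eqref{eq:sum} is
\[
\frac12\sum_{k\ge0}\binom{-1/2}{k}^2\alpha^{2k}=\frac{K(\alpha)}\pi .
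\]
This agrees with the eigenvalues $\pi(2k+1)/(2K(\alpha))$, $k\geq0$, found in \cite{SS}.

\section{The case of differential operators}\label{sec:diff}

Write $D=-\ii\,\dd/\dd x$. The coefficients below are complex square matrices.

\begin{cor}
Let $\mathcal L$ be one of the following operators of order $n\ge1$.
\begin{enumerate}
\item[(i)] The closure in $L^2(\R)$, from the Schwartz space, of $\sum_{j+k\le n}C_{jk}x^jD^k$, where $\sum_{j+k=n}C_{jk}x^j\xi^k$ is invertible for all real $(x,\xi)\ne0$. Put $d=n/2$.
\item[(ii)] The closure in $L^2(\R/2\pi\Z)$, from smooth functions, of $\sum_{k\le n}C_k(x)D^k$, where the $C_k$ are trigonometric polynomials and $C_n(x)$ is invertible for all real $x$. Put $d=n$.
\end{enumerate}
If $\sigma(\mathcal L)\ne\C$, then the eigenvalues of $\mathcal L$ satisfy \eqref{eq:main}.
\end{cor}

\begin{proof}
(i) Write $\mathcal L$ in terms of the products $(\mathsf a^*)^\mu\mathsf a^\nu$, $\mu+\nu\le n$, of creation and annihilation operators. In the Hermite basis, such a product has the entries $(j!/k!)^{1/2}k(k-1)\cdots(k-\nu+1)$ for $k-j=\nu-\mu$. This is \eqref{eq:J} with $s=1/2$, and $a(e^{\ii t})$ is the leading symbol of $\mathcal L$ at $(\sqrt2\cos t,\sqrt2\sin t)$.

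(ii) Put the Fourier modes $e^{\ii jx}$ and $e^{-\ii(j+1)x}$ into the $j$th block. This gives \eqref{eq:J} with $s=0$ and $a(e^{\ii t})=C_n(-t)\oplus(-1)^nC_n(t)$.
\end{proof}

The operator $e^{\ii x}(D+\zeta)$ has spectrum $\C$ for $\zeta\in\Z$ and empty spectrum otherwise, cf.\ Seeley \cite{Se}. Hence the assumption $\sigma(J)\ne\C$ in Theorem~\ref{thm:main} cannot be dropped, and the family of rays can be empty.

\appendix

\section{Subharmonic functions}\label{app:sub}

We use the following facts. For (S1) and (S2) see \cite[Sec.~3.2]{Ho}. Fact (S3) is the classical property that a plane set thin at a point misses arbitrarily small circles around it, see \cite[Sec.~5.4]{Ra}.

\begin{enumerate}
\item[(S1)] A sequence of subharmonic functions in a domain, locally uniformly bounded above, either tends to $-\infty$ locally uniformly or has a subsequence converging in $L^1_{\rm loc}$ to a subharmonic $v$. Along such a subsequence, $\limsup\sup_Vv_n\le\sup_Vv$ for every compact $V$.
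\item[(S2)] A subharmonic function $v\not\equiv-\infty$ belongs to $W^{1,1}_{\rm loc}$. Convergence of subharmonic functions in $L^1_{\rm loc}$ implies convergence of their gradients in $L^1_{\rm loc}$.
\item[(S3)] If $u$ is subharmonic near $0$, $u(0)>-\infty$ and $\eps>0$, then $u>u(0)-\eps$ on arbitrarily small circles centered at $0$.
\end{enumerate}

\section{Growth along the integers}\label{app:growth}

Fix $\theta\in(0,\pi/8)$, and let $H_\pm=\{\Re(\eta e^{\mp\ii\theta})\ge0\}$ and $V=\{|\arg\eta|\le\pi/4\}$. Call a function \emph{negligible} if it is $O(e^{-\delta|\eta|})$ in $V$ for some $\delta>0$. Let $\mathcal R$ consist of the entire functions $f=f_+$ for which there is an entire $f_-$ such that $f_+-f_-$ is negligible and $\log|f_\pm|\le o(|\eta|)$ in $H_\pm$. This is a ring, invariant under the shifts $f\mapsto f(\cdot+h)$ with $h>0$.

\begin{lem}\label{lem:reg}
Let $f\in\mathcal R$ not be negligible. Then $R^{-1}\log|f(R\,\cdot)|\to0$ in $L^1_{\rm loc}(\operatorname{int}H_+)$ as $R\to\infty$, and $n^{-1}\log|f(n)|\to0$ in density.
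\end{lem}

\begin{proof}
Suppose that the first claim fails. By (S1), along some $R_k\to\infty$ there is a limit $v\le0$, possibly $-\infty$, with $v\not\equiv0$. The maximum principle gives $v<0$. As $f_+-f_-$ is negligible, the same holds for $f_-$ along a subsequence. Put
\[
V_\pm=\{-\pi/4\le\pm\arg\eta\le\pi/2+\theta/2\}.
\]
By (S1), there is $c>0$ such that $|f_\pm|\le e^{-cR_k}$ on $V_\pm\cap\{|\eta|=R_k\}$ for large $k$. Decrease $c$ so that $(f_+-f_-)e^{c|\eta|}$ is bounded in $V$.

The functions $G_\pm=f_\pm\exp(c\eta e^{\mp\ii\theta/4})$ are uniformly bounded on these arcs and on the rays $\pm\arg\eta=\pi/2+\theta/2$. The other boundary ray of $V_+$, where $\arg\eta=-\pi/4$, lies in $V_-$. On it,
\[
|G_+|\le|G_-|\exp\Big(c|\eta|\big(\cos\tfrac{\pi+\theta}4-\cos\tfrac{\pi-\theta}4\big)\Big)+C\le\tfrac12|G_-|+C',
\]
and there is a symmetric bound for $G_-$. Let $M_k$ be the larger of the maxima of $|G_\pm|$ on $V_\pm\cap\{|\eta|\le R_k\}$. The maximum principle gives $M_k\le M_k/2+C$. So $G_+$ is bounded in $V_+\supset V$ and $f$ is negligible, a contradiction.

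For the second claim, let $\eta_1,\dots,\eta_k$ be the zeros of $f$ with $|\eta-R|\le R/2$. The first claim gives $k=o(R)$. The function $\log|f(\eta)|+\sum_j\log(R/|\eta-\eta_j|)$ is harmonic in this disc and the mean of its modulus is $o(R)$. Hence it is $o(R)$ uniformly for $|\eta-R|\le R/3$.

Remove the $O(k)$ integers within distance $1$ of a zero. For each $j$, the non-negative numbers $\log(R/|n-\eta_j|)$ add up to $O(R)$ over the remaining integers $n\in[2R/3,4R/3]$. By Chebyshev's inequality, $\sum_j\log(R/|n-\eta_j|)\le\eps R$ for all but $O(k/\eps)=o(R)$ of them.
\end{proof}

\begin{lem}\label{lem:sum}
Let $f_1,\dots,f_k\in\mathcal R$, $k\ge1$, be non-negligible. Let $|\omega_j|=1$, and suppose that no ratio $\omega_i/\omega_j$ with $i\ne j$ is a root of unity. Then $F(n)=\sum_j\omega_j^nf_j(n)$ satisfies $n^{-1}\log|F(n)|\to0$ in density.
\end{lem}

\begin{proof}
The upper bound is clear. For the lower bound we use induction on $k$, the case $k=1$ being Lemma~\ref{lem:reg}. Suppose that $|F(n)|\le e^{-\eps n}$ on a set $\mathcal B$ of positive upper density. The translates of $\mathcal B$ cannot be pairwise disjoint up to density zero, so $\mathcal B\cap(\mathcal B-h)$ has positive upper density for some $h\in\N$. On this set,
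\[
\omega_k^{-h}f_k(n)F(n+h)-f_k(n+h)F(n)=\sum_{j<k}\omega_j^n\tilde f_j(n)
\]
is exponentially small, where
\[
\tilde f_j=(\omega_j/\omega_k)^hf_k\,f_j(\cdot+h)-f_j\,f_k(\cdot+h)\in\mathcal R .
\]
By Lemma~\ref{lem:reg} and (S2), $(f_j'/f_j)(R\,\cdot)\to0$ in $L^1_{\rm loc}$. Integrating over segments of length $h$, we find that $f_j(R\eta+h)/f_j(R\eta)\to1$ locally in measure. Thus $(\tilde f_j/(f_jf_k))(R\,\cdot)\to(\omega_j/\omega_k)^h-1\ne0$ locally in measure. By Lemma~\ref{lem:reg} for $f_j$ and $f_k$, no $\tilde f_j$ is negligible. This contradicts the induction hypothesis.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:growth}]
We first continue $G(\zeta)=\sum_{n\ge1}F(n)e^{-n\zeta}$ analytically. Let $c$ be holomorphic and subexponential in $\mathbb S$, and let $|\theta|\le\pi/8$. Lindel\"of's formula \cite{Li} reads
\[
\sum_{n\ge1}c(n)e^{-n\zeta}=\frac{\ii}2\int_{\frac12+\ii e^{-\ii\theta}\R}\frac{c(\eta)\,e^{-\eta(\zeta-\ii\pi)}}{\sin\pi\eta}\,\dd\eta .
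\]
For $\zeta\in\ii\pi+e^{\ii\theta}(0,\infty)$ it follows by closing the contour to the right. The integral converges in the strip $|\Im(e^{-\ii\theta}(\zeta-\ii\pi))|<\pi\cos\theta$. By periodicity, the sum extends to the complement of $2\pi\ii\Z-e^{\ii\theta}[0,\infty)$, with local bounds that depend only on the bounds for $c$.

Apply this to $c(\cdot,y)$ at the point $\zeta-g(y)$, integrate as in \eqref{eq:class}, and let $\eps\to0$. With $\cS'=\cS+2\pi\ii\Z$, we find that $G$ extends holomorphically to
\[
\{\Re\zeta>-M\}\setminus\big(\cS'-e^{\ii\theta}[0,\infty)\big),\qquad|\theta|\le\pi/8 .
\]
The domains involved are invariant under translation by $e^{\ii\theta}[0,\infty)$. Hence the extensions for different $\eps$ agree with each other, and with the series in its half-plane of convergence.

Let $\sigma_0=\limsup n^{-1}\log|F(n)|$. If $\sigma_0\le-M$, there is nothing to prove. Otherwise $G$, being a power series in $e^{-\zeta}$, has a singular point on the line $\Re\zeta=\sigma_0>-M$. A point outside $\cS'$ avoids the cuts for some $\theta$, so it is regular. Thus the singular points on this line are, modulo $2\pi\ii$, finitely many points $\zeta_j\in\cS$. In particular $\sigma_0\in\Re\cS$.

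Choose $\theta_1\in(0,\pi/8)$ so that no $\zeta_j$ lies on a cut of direction $\pm\theta_1$ issuing from another point of $\cS'$. For small $r$, the two extensions together continue $G(\zeta_j+t)$ to the sector $0<|t|\le r$, $|\arg t|<\pi+\theta_1$ on the surface of the logarithm. With $\theta=\theta_1/2$, put
\[
f_{j,\pm}(\eta)=\frac1{2\pi\ii}\int G(\zeta_j+t)\,e^{\eta t}\,\dd t,\qquad t=re^{\ii\varphi},\quad -\pi\mp\theta\le\varphi\le\pi\mp\theta .
\]
Contracting the arc to the two sides of the segment $[0,-re^{\mp\ii\theta}]$ and an arbitrarily small circle shows that $\log|f_{j,\pm}|\le o(|\eta|)$ in $H_\pm$. The difference $f_{j,+}-f_{j,-}$ comes from the arcs $|\varphi\pm\pi|\le\theta$, so it is negligible. Hence $f_j:=f_{j,+}\in\mathcal R$.

In Cauchy's formula for $F(n)$, move the contour to $\Re\zeta=\sigma_0-\delta$ with a small $\delta>0$, passing to the right of each $\zeta_j$ along the circle of radius $r$. This gives
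\[
F(n)=\sum_je^{n\zeta_j}f_j(n)+O\big(e^{(\sigma_0-\delta)n}\big).
\]
After decreasing $\delta$, we may move the negligible $f_j$ into the remainder. At least one term is left, by the definition of $\sigma_0$. By the hypothesis on $\cS$, no $e^{\zeta_i-\zeta_j}$ with $i\neq j$ is a root of unity. Lemma~\ref{lem:sum} now shows that $n^{-1}\log|F(n)|\to\sigma_0$ in density.
\end{proof}

\end{document}
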